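\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,theorem}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Lc{{\cal L}}
\def\Hc{{\cal H}}
\def\Ic{{\cal I}}
\def\eps{\varepsilon}
\def\trans{^{\scriptscriptstyle{\intercal}}}
\def\Id{\mathrm{Id}}
\def\ep{\hbox{ }\hfill$\Box$\par\vspace{3mm}}
\def\HC{\textup{\textbf{(HC)}}}
\def\HL{\textup{\textbf{(H$\lambda$)}}}
\def\HB{\textup{\textbf{(H$b$)}}}
\allowdisplaybreaks

\begin{document}

\title{Comparison Principle for Nonlocal Bellman Equations with\\ State Dependent and Degenerate Intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}
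\maketitle

\begin{abstract}
We study integro-partial differential equations of Hamilton-Jacobi-Bellman type whose L\'evy measure $\lambda(x,a,\cdot)$ depends on the state $x$ as well as on the control $a$. We assume neither ellipticity nor a L\'evy-It\^o representation, and the family of measures need not be dominated. For operators of order at least one, comparison between viscosity sub and supersolutions has been an open problem in this setting. We prove it under a continuity condition in a weighted Hellinger distance and a Lipschitz condition on the compensators. For symmetric measures of order $\sigma$, it suffices that the density be of class $C^\alpha$ in $x$ for some $\alpha>\sigma$, and the density may vanish anywhere. The threshold $\sigma$ is sharp. Without symmetry, we show that comparison can fail for a linear equation with a $C^\infty$ density, for every order $\sigma>1$. The proof randomizes the second point in the doubling of variables and penalizes its matrix of second moments. As a consequence, we also obtain well-posedness of the martingale problem for the corresponding degenerate L\'evy-type operators.
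\end{abstract}

\vspace{3mm}

\noindent{\bf 2020 Math Subject Classification:} 35R09, 35B51, 49L25, 60J76, 93E20.

\section{Introduction}

In \cite{cc16}, Choukroun and Cosso gave a probabilistic representation, together with a comparison theorem, for Hamilton-Jacobi-Bellman (HJB) equations whose L\'evy measure $\lambda(a,\cdot)$ varies with the control $a$ and need not be dominated. In their model the state affects the size of the jumps, but not their intensity. Here the intensity depends on the state too, and we consider the equation
\begin{equation}\label{HJB}
\partial_t v+\sup_{a\in A}\big[\Lc^a v+f(x,a)\big]\ =\ 0,\qquad\text{on }[0,T)\times\R^d,
\end{equation}
where, with $E=\R^d\backslash\{0\}$,
\begin{equation}\label{L}
\Lc^a\varphi(x)\ =\ b(x,a)\cdot D\varphi(x)+\int_E\big(\varphi(x+z)-\varphi(x)-z\cdot D\varphi(x)1_{\{|z|\le1\}}\big)\lambda(x,a,dz).
\end{equation}
The underlying process has jump rates which depend on its own position, as in \cite{jp82}. We ask whether a bounded upper semicontinuous (usc) subsolution lies below a bounded lower semicontinuous (lsc) supersolution as soon as it does so at time $T$. The model case is
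\begin{equation}\label{model}
\lambda(x,a,dz)\ =\ k(x,a,z)\,\nu(a,dz),\qquad\sup_{a\in A}\int_E\Big(1\wedge\frac{|z|^2}{\eps^2}\Big)\nu(a,dz)\ \le\ C\eps^{-\sigma},\quad 0<\eps\le1,
\end{equation}
where $\sigma\in(0,2)$ is called the order, and the density $k\ge0$ is regular in $x$ but is allowed to vanish.

For diffusions the question has a classical answer. A nonnegative diffusion matrix with bounded second derivatives has a Lipschitz square root (see Section 5.2 in \cite{sv79}), and this is enough for uniqueness. No such representation is available for \eqref{L}, and comparison for $x$-dependent L\'evy measures is a long-standing problem, discussed in \cite{bi08}, \cite{ms15}, and \cite{gms19}. Comparison is known for bounded measures \cite{at96} and for translation invariant equations \cite{cs09}. It is also known for operators of L\'evy-It\^o form, in which $\lambda(x,a,\cdot)$ is the image of a fixed measure under a map that is Lipschitz in $x$, see \cite{jk06} and \cite{bi08}. Guillen, Mou, and \'Swi\k{e}ch \cite{gms19} extended this class to measures which are Lipschitz in $x$ for an optimal transport distance; see also \cite{kol11} and \cite{dfkn24}. Their paper is the closest earlier work. In the model case it covers Lipschitz densities when $\sigma<1$. For $\sigma\ge1$, however, the transport condition can fail even if $k$ is smooth and bounded away from zero (Remark \ref{R:transport}). Other results rely on a source of regularity, such as ellipticity or an a priori H\"older bound on a solution \cite{ms15}, \cite{serra15}, or a coercive gradient term \cite{cllt24}.

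The situation is similar for the martingale problem of a single operator. Uniqueness is known under nondegeneracy assumptions, see for instance \cite{bass88} and \cite{mp14}. Under further conditions on the symbols, it is known for finite sums of L\'evy generators with smooth coefficients \cite{kol04}. Kallsen and Kr\"uhner \cite{kk20} showed that it may fail for an analytic symbol. In their examples the jump sizes vary with the state, so the measures are not of the form \eqref{model} with a regular $k$.

Our main result, Theorem \ref{T:main}, is a comparison principle for \eqref{HJB} under two conditions: continuity of $\lambda$ with respect to $x$ in a weighted Hellinger distance, and a Lipschitz bound on the compensated drift. Together with two counterexamples, it gives the following picture in the model case, with $b$ Lipschitz in $x$.
\begin{enumerate}
\item[(a)] If the measures are symmetric and $k$ is of class $C^\alpha$ in $x$ for some $\alpha>\sigma$, then comparison holds. No lower bound on $k$ and no regularity in $z$ is required, and the measures $\nu(a,\cdot)$ may be mutually singular.
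\item[(b)] If $\alpha<\sigma$ and $d\ge2$, then comparison can fail, even for a linear equation with a rotationally invariant kernel.
\item[(c)] If symmetry is dropped, then for every $\sigma>1$ comparison can fail for a linear equation with $k$ of class $C^\infty$.
\end{enumerate}
Statement (a) is the nonlocal counterpart of the $C^2$ condition for degenerate diffusions. Statement (c) shows that the known result for Lipschitz densities of order $\sigma<1$ cannot be extended to any order $\sigma>1$ by assuming more smoothness. To the best of our knowledge (a) is new for $\sigma\ge1$, already for linear equations, and so is (c). Statement (b) is an adaptation of Girsanov's example \cite{gir62}.

The method is loosely related to the \emph{randomization} used in \cite{cc16}, which in turn builds on \cite{kp15}. There, the variable entering the intensity is replaced by an auxiliary random one, the jumps are described conditionally on it, and a penalization recovers the original problem. We randomize the second point of the doubling of variables instead of the control. Backward SDEs will not be needed.

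To see why randomization helps, recall that the usual argument compares a subsolution at $x$ with a supersolution at a nearby point $y$. Jumps made by only one of the two points occur at rate $|\lambda(x,a,\cdot)-\lambda(y,a,\cdot)|$. This rate is of first order in the Hellinger distance, which is too large when $\sigma\ge1$. One may try to push $y$ back towards $x$ by changing the intensity of its jumps, at a price which is only quadratic in the Hellinger distance. But a jump $z$ pushes only along $z$, and this is useless when $z$ is orthogonal to $y-x$. We therefore replace $y$ by a random point $Y$, and we maximize over $x$ and over the law of $Y$ the quantity
\[
u(t,x)-\E\big[w(t,Y)\big]-\frac14\bigg|\bigg(\frac{\E[(Y-x)(Y-x)\trans]}{4\eps^2}-\Id\bigg)^{\!+}\bigg|^2
\]
(up to a doubling of the time variable and some small corrections). The penalty is active only in directions where $Y-x$ has a second moment of order $\eps^2$. In those directions the push is effective, and it cancels the first order term. Convexity of the equation lets all the values of $Y$ use the control selected at $x$. In this respect the argument is related to Krylov's shaking of the coefficients \cite{kry00}, with the mollifier replaced by an optimized law.

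We do not treat nonconvex (Isaacs) equations, additional local second order terms, or the borderline case $\alpha=\sigma$. In particular, our theorem does not contain the results of \cite{bi08} and \cite{gms19}.

Section 2 contains the assumptions and the pointwise form of the viscosity inequalities. The randomized doubling of variables is developed in Section 3. In Section 4 we prove the comparison theorem and apply it to the Cauchy problem and to the martingale problem. Section 5 gives the counterexamples. Two technical proofs are deferred to the Appendix.

\section{Notations and preliminaries}

We fix $T>0$ and a compact metric space $A$. We write $\|\cdot\|$ for the supremum norm and $C_b^2$ for the space of functions which are bounded and continuous together with their derivatives up to order two. Matrices carry the Frobenius norm $|\cdot|$, and $S^+$ is the positive part of a symmetric matrix $S$. The letter $C$ denotes constants which may change from line to line. If two measures $\lambda,\lambda'$ on $E$ have densities $r^2,r'^2$, with $r,r'\ge0$, with respect to a $\sigma$-finite measure $m$, we set $(\sqrt\lambda-\sqrt{\lambda'})^2:=(r-r')^2m$. This measure does not depend on the choice of $m$.

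The data are functions $b\colon\R^d\times A\to\R^d$ and $f\colon\R^d\times A\to\R$, and nonnegative Borel measures $\lambda(x,a,\cdot)$ on $E$. We begin with the standing conditions.

\vspace{3mm}

\noindent\HC
\begin{itemize}
\item[(i)] $b$ and $f$ are bounded, and $f(\cdot,a)$ is uniformly continuous, uniformly in $a$.
\item[(ii)] $\sup_{x,a}\int_E(1\wedge|z|^2)\lambda(x,a,dz)<\infty$, and
\[
\lim_{\delta\to0^+}\ \sup_{x,a}\int_{\{|z|\le\delta\}\cup\{|z|\ge1/\delta\}}(1\wedge|z|^2)\lambda(x,a,dz)\ =\ 0.
\]
\item[(iii)] For all $x\in\R^d$ and $\varphi\in C_b^2(\R^d)$, the map $a\mapsto\Lc^a\varphi(x)+f(x,a)$ is continuous.
\end{itemize}

The dependence on $x$ is measured by the following quantities, defined for $0<\eps\le1$:
\begin{align*}
\Hc_\eps(x,y,a)\ &=\ \int_E\Big(1\wedge\frac{|z|^2}{\eps^2}\Big)\Big(\sqrt{\lambda(x,a,\cdot)}-\sqrt{\lambda(y,a,\cdot)}\Big)^2(dz),\\
b_\eps(x,a)\ &=\ b(x,a)-\int_{\{\eps<|z|\le1\}}z\,\lambda(x,a,dz).
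\end{align*}

\noindent\HL\quad $\omega(\eps):=\sup\{\Hc_\eps(x,y,a)\colon|x-y|\le\eps,\ a\in A\}$ tends to zero as $\eps\to0^+$.

\vspace{3mm}

\noindent\HB\quad There is $L\ge0$ such that $|b_\eps(x,a)-b_\eps(y,a)|\le L\eps$ whenever $|x-y|\le\eps\le1$ and $a\in A$.

\vspace{3mm}

The next proposition, proved in the Appendix, checks these conditions in the model case. For $\alpha\in(0,1]$, $C^\alpha$ denotes the space of bounded $\alpha$-H\"older functions. For $\alpha\in(1,2]$, it denotes the space of bounded functions with gradient in $C^{\alpha-1}$.

\begin{Proposition}\label{P:model}
Let $\lambda(x,a,dz)=k(x,a,z)\nu(a,dz)$, where the functions $k(\cdot,a,z)\ge0$ are bounded in $C^\alpha$, uniformly in $(a,z)$, for some $\alpha\in(0,2]$. Suppose that
\begin{equation}\label{order}
\lim_{\eps\to0^+}\ \eps^\alpha\sup_{a\in A}\int_E\Big(1\wedge\frac{|z|^2}{\eps^2}\Big)\nu(a,dz)\ =\ 0.
\end{equation}
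Then \HL{} holds. If moreover $b$ is Lipschitz in $x$, uniformly in $a$, then \HB{} holds in each of the following cases:
\begin{itemize}
\item[\textup{(i)}] the measures $\lambda(x,a,\cdot)$ are invariant under $z\mapsto-z$;
\item[\textup{(ii)}] $\alpha\ge1$ and $\sup_a\int_{\{|z|\le1\}}|z|\,\nu(a,dz)<\infty$.
\end{itemize}
\end{Proposition}

\begin{Remark}\label{R:transport}
{\rm
Condition \eqref{order} holds under \eqref{model} when $\alpha>\sigma$. When $\alpha=2$, it holds for every L\'evy measure $\nu$ which does not depend on $a$, by dominated convergence.

For an example outside the scope of transport conditions, let $e$ be a unit vector, $\sigma\in[1,2)$, and $\lambda(x,\cdot)=k(x)\sum_{n\ge1}2^{\sigma n}(\delta_{2^{-n}e}+\delta_{-2^{-n}e})$, with $k$ smooth and nonconstant. In any coupling of $\lambda(x,\cdot)$ and $\lambda(y,\cdot)$, with the origin as a reservoir of mass, a mass at least $2^{\sigma n}|k(x)-k(y)|$ must travel to or from the atom $2^{-n}e$ over a distance at least $2^{-n-1}$. Hence the $p$-th power of the transport distance of order $p$ is at least $c|k(x)-k(y)|$, and it is infinite for $p=1$ if $k(x)\ne k(y)$. So $\lambda$ is not Lipschitz in $x$ for any $p\in[1,2]$.
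\ep
}
\end{Remark}

\begin{Lemma}\label{L:cont}
Assume \HC, \HL, and \HB. For all $x,y\in\R^d$, $a\in A$, and $\eps\in(0,1]$,
\begin{equation}\label{chain}
\Hc_\eps(x,y,a)\ \le\ \omega(\eps)\Big(1+\frac{|x-y|}{\eps}\Big)^2,\qquad|b_\eps(x,a)-b_\eps(y,a)|\ \le\ L(\eps+|x-y|).
\end{equation}
If $|x-y|\le\eps$, then
\begin{equation}\label{TV}
|b(x,a)-b(y,a)|+\int_E(1\wedge|z|^2)\big|\lambda(x,a,\cdot)-\lambda(y,a,\cdot)\big|(dz)\ \le\ L\eps+C\sqrt{\omega(\eps)}.
\end{equation}
In particular, for $\varphi\in C_b^2([0,T]\times\R^d)$, the function $\Lc^a\varphi$ is bounded and continuous in $(t,x)$, uniformly in $a$.
\end{Lemma}
\textbf{Proof.}
Split the segment $[x,y]$ into at most $1+|x-y|/\eps$ pieces of length at most $\eps$. Since $\sqrt{\Hc_\eps}$ is an $L^2$ distance, the triangle inequality gives \eqref{chain}. Both $1\wedge|z|^2$ and $|z|1_{\{\eps<|z|\le1\}}$ are bounded by $(1\wedge|z|/\eps)(1\wedge|z|)$. Thus \eqref{TV} follows from $|r^2-r'^2|=|r-r'|(r+r')$, the Cauchy-Schwarz inequality, and \HB. Finally, the integrand in \eqref{L}, divided by $1\wedge|z|^2$, is bounded and is continuous in $(t,x)$ uniformly for bounded $z$. With \eqref{TV} and \HC(ii), this proves the last assertion.
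\ep

For localization, fix a smooth $\chi\colon\R^d\to[0,1]$ with $\chi=0$ on $\{|x|\le1\}$ and $\chi=1$ on $\{|x|\ge2\}$, and let $\chi_R=\chi(\cdot/R)$, $R\ge1$. By \HC,
\begin{equation}\label{chi}
\sup_{x,a}|\Lc^a\chi_R(x)|\ \le\ \frac CR+C\sup_{x,a}\int_{\{|z|>1\}}\Big(1\wedge\frac{|z|}R\Big)\lambda(x,a,dz)\ \overset{R\to\infty}{\longrightarrow}\ 0.
\end{equation}

\begin{Definition}
A bounded usc $($resp.\ lsc$)$ function $u$ on $[0,T]\times\R^d$ is a \textbf{viscosity subsolution} $($resp.\ \textbf{supersolution}$)$ of \eqref{HJB} if
\[
\partial_t\varphi(t,x)+\sup_{a\in A}\big[\Lc^a\varphi(t,x)+f(x,a)\big]\ \ge\ 0\qquad(\text{resp. }\le\ 0)
\]
whenever $\varphi\in C_b^2([0,T]\times\R^d)$ and $u-\varphi$ attains its global maximum $($resp.\ minimum$)$ at a point $(t,x)$ with $t<T$. A \textbf{viscosity solution} is a function with both properties.
\end{Definition}

We say that $\varphi$ \emph{touches $u$ from above} (resp.\ \emph{below}) at $(t,x)$ if $\varphi$ is of class $C^2$ near $(t,x)$ and $u-\varphi$ has a local maximum (resp.\ minimum) there, relative to $[0,T]\times\R^d$. For a bounded Borel function $u$ and $P\in\R^d$, set $\Delta_zu(t,x)=u(t,x+z)-u(t,x)$ and
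\[
\Ic^a[u,P](t,x)\ =\ b(x,a)\cdot P+\int_E\big(\Delta_zu(t,x)-z\cdot P\,1_{\{|z|\le1\}}\big)\lambda(x,a,dz),
\]
provided that the integral converges absolutely. In that case, for every $\eps\in(0,1]$,
\begin{equation}\label{Ieps}
\Ic^a[u,P](t,x)\ =\ b_\eps(x,a)\cdot P+\int_E\big(\Delta_zu(t,x)-z\cdot P\,1_{\{|z|\le\eps\}}\big)\lambda(x,a,dz).
\end{equation}
The following pointwise form of the viscosity inequalities is of a familiar type, see \cite{cs09}. Since our measures are not dominated, we include a proof in the Appendix.

\begin{Lemma}\label{L:point}
Assume \HC{} and let $(t,x)\in[0,T)\times\R^d$.
\begin{itemize}
\item[\textup{(i)}] If $\varphi$ touches a subsolution $u$ from above at $(t,x)$, then, for some $a\in A$, $\Ic^a[u,D\varphi]$ is well defined at $(t,x)$ and $\partial_t\varphi+\Ic^a[u,D\varphi]+f(x,a)\ge0$ there.
\item[\textup{(ii)}] If $\varphi$ touches a supersolution $w$ from below at $(t,x)$, then, for every $a\in A$, $\Ic^a[w,D\varphi]$ is well defined at $(t,x)$ and $\partial_t\varphi+\Ic^a[w,D\varphi]+f(x,a)\le0$ there.
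\end{itemize}
\end{Lemma}

A slightly concave change of unknown adds a quadratic term to the supersolution inequality. This term will pay for the changes of intensity.

\begin{Lemma}\label{L:concave}
Assume \HC. Let $w$ be a supersolution with $|w|\le K$, where $K\ge1$. Let $0<\eta\le1/(2K)$ and $W=w-\eta w^2/2$. Then $W$ is lsc and $|W|\le2K$. If $\varphi$ touches $W$ from below at $(s,y)$, with $s<T$, then at this point, for every $a\in A$,
\begin{equation}\label{super}
\partial_t\varphi+\Ic^a[W,D\varphi]+\frac\eta5\int_E(\Delta_zW)^2\lambda(y,a,dz)+f(y,a)\ \le\ \eta K\|f\|,
\end{equation}
and both integrals converge absolutely.
\end{Lemma}
\textbf{Proof.}
The map $\gamma(r)=r-\eta r^2/2$ is an increasing diffeomorphism of $(-\infty,1/\eta)$ onto its image, and $1/2\le\gamma'\le3/2$ on $[-K,K]$. This gives the first claim. We may assume $\varphi(s,y)=W(s,y)$. Then $\gamma^{-1}\circ\varphi$ touches $w$ from below at $(s,y)$, and its first derivatives there are those of $\varphi$ divided by $c:=1-\eta w(s,y)$. Apply Lemma \ref{L:point}(ii), multiply by $c$, and use
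\[
c\,\Delta_zw\ =\ \Delta_zW+\frac\eta2(\Delta_zw)^2,\qquad|\Delta_zW|\ \le\ \frac32|\Delta_zw|,\qquad|c-1|\ \le\ \eta K.
\]
This yields \eqref{super}. As for integrability, $\Delta_zW-z\cdot D\varphi1_{\{|z|\le1\}}$ is bounded from below by $-C(1\wedge|z|^2)$, and its sum with $\eta(\Delta_zw)^2/2\ge0$ is integrable. Hence both terms are integrable.
\ep

The quadratic term is used through the following inequality. For $r,\theta\in\R$, $|\Delta|\le4K$, and $0<\eta\le1/(2K)$,
\begin{equation}\label{young}
\big((r+\theta)^2-r^2\big)\Delta\ \le\ \frac\eta5r^2\Delta^2+\Big(\frac5\eta+4K\Big)\theta^2\ \le\ \frac\eta5r^2\Delta^2+\frac7\eta\theta^2.
\end{equation}
In words, the intensity $r^2$ can be replaced by $(r+\theta)^2$ at the price $7\theta^2/\eta$.

\section{Doubling of variables with a randomized second point}

The equation plays no role in this section. Let $K\ge1$, and let $U$ be a bounded usc function and $W$ an lsc function on $[0,T]\times\R^d$, with $|W|\le2K$. We suppose that, for some $R>0$,
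\begin{equation}\label{UW}
\sup(U-W)\ >\ 0,\qquad U(t,x)\ \le\ -2K\quad\text{for }|x|\ge2R.
\end{equation}

\subsection{The penalized maximization problem}

For a symmetric $d\times d$ matrix $S$, let $\Psi(S)=\frac14|(S-\Id)^+|^2$. Thus $4\Psi(S)$ is the squared distance from $S$ to the set $\{S'\le\Id\}$. It follows that $\Psi$ is continuous and nondecreasing. Moreover, setting $M=(S-\Id)^+$, we have $S-M\le\Id$, and therefore, for all symmetric $H$,
\begin{equation}\label{Psi}
\Psi(S+H)\ \le\ \frac14|M+H|^2\ =\ \Psi(S)+\frac12\mathrm{tr}(MH)+\frac14|H|^2.
\end{equation}
Given $\eps\in(0,1]$ and a probability measure $\mu$ on $[0,T]\times\R^d$ with finite second moment, define
\[
\zeta(x,y)\ =\ \frac{y-x}{2\eps},\qquad S(x,\mu)\ =\ \int\zeta(x,y)\zeta(x,y)\trans\mu(ds,dy),
\]
\[
\Phi_\eps(t,x,\mu)\ =\ U(t,x)-\int\Big(W(s,y)+\frac{(s-t)^2}{2\eps^2}\Big)\mu(ds,dy)-\Psi\big(S(x,\mu)\big).
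\]

\begin{Lemma}\label{L:max}
The functional $\Phi_\eps$ has a maximum point $(t_\eps,x_\eps,\mu_\eps)$ such that $\mu_\eps$ has finite support. As $\eps\to0^+$, we have $\Psi(S(x_\eps,\mu_\eps))\to0$, the points $(t_\eps,x_\eps)$ remain bounded, and each of their limit points maximizes $U-W$.
\end{Lemma}
\textbf{Proof.}
Taking $\mu=\delta_{(t,x)}$, we see that $\sup\Phi_\eps\ge\sup(U-W)>0$. If $\Phi_\eps(t,x,\mu)>0$, then $|x|\le2R$ by \eqref{UW}, and the two penalties are bounded by $\|U\|+2K$. Hence
\begin{equation}\label{moment}
\int\big(|s-t|^2+|y-x|^2\big)\mu(ds,dy)\ \le\ C\eps^2,
\end{equation}
with $C$ independent of $\eps$. A maximizing sequence thus has a subsequence along which $(t_n,x_n)\to(t,x)$, $\mu_n\to\mu$ weakly, and $S(x_n,\mu_n)\to S'$. By the portmanteau theorem, $\liminf\int Wd\mu_n\ge\int Wd\mu$ and $S'\ge S(x,\mu)$. Since $U$ is usc and $\Psi$ is nondecreasing, $(t,x,\mu)$ is a maximum point.

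For fixed $(t,x)$, $\Phi_\eps$ depends on $\mu$ only through finitely many integrals. By the Richter-Tchakaloff theorem (see \cite{bt06}), the integrals of finitely many integrable functions against a probability measure are reproduced by some finitely supported probability measure. So $\mu$ can be taken with finite support.

Finally, suppose that $(t_\eps,x_\eps)\to(t,x)$ along a sequence $\eps\to0^+$. Then $\mu_\eps\to\delta_{(t,x)}$ by \eqref{moment}, and
\[
\sup(U-W)+\limsup\Psi\big(S(x_\eps,\mu_\eps)\big)\ \le\ \limsup\Big(U(t_\eps,x_\eps)-\int Wd\mu_\eps\Big)\ \le\ (U-W)(t,x).
\]
The remaining assertions follow.
\ep

From now on, $\eps$ is so small that $\Psi(S(x_\eps,\mu_\eps))\le1/4$. We write $(t,x)=(t_\eps,x_\eps)$ and $\mu_\eps=\sum_jp_j\delta_{(s_j,y_j)}$, with $p_j>0$, and we set
\[
\zeta_j=\zeta(x,y_j),\qquad S=\sum_jp_j\zeta_j\zeta_j\trans,\qquad M=(S-\Id)^+,
\]
\[
\tau_j=\frac{t-s_j}{\eps^2},\qquad P_j=-\frac{M\zeta_j}{2\eps},\qquad\tau=\sum_jp_j\tau_j,\qquad P=\sum_jp_jP_j.
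\]
Since $|M|\le1$, we have
\begin{equation}\label{SM}
0\ \le\ M\ \le\ \Id,\qquad S\ \le\ 2\,\Id,\qquad SM\ =\ M^2+M\ \ge\ M.
\end{equation}
The last inequality is what we gain from the randomization. For $z\in E$, we also use the notations
\[
\xi=\frac z{2\eps},\qquad Q=M\xi\cdot\xi,\qquad\Delta=\Delta_zU(t,x),\qquad\Delta_j=\Delta_zW(s_j,y_j),
\]
\[
D\ =\ \Delta-z\cdot P,\qquad D_j\ =\ \Delta_j-z\cdot P_j\ =\ \Delta_j+M\zeta_j\cdot\xi.
\]

\begin{Lemma}\label{L:opt}
\begin{itemize}
\item[\textup{(i)}] For every $j$, $W$ is touched from below at $(s_j,y_j)$ by a polynomial with time derivative $\tau_j$ and gradient $P_j$ at that point. Moreover, for all $z\in E$,
\begin{equation}\label{optW}
|s_j-t|\ \le\ \sqrt{8K}\,\eps,\qquad|M\zeta_j|\ \le\ \sqrt{8K},\qquad D_j\ \ge\ -\frac Q2.
\end{equation}
\item[\textup{(ii)}] $U$ is touched from above at $(t,x)$ by a polynomial with time derivative $\tau$ and gradient $P$ at that point.
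\item[\textup{(iii)}] For all $z\in E$ and all numbers $q_j\in[0,1]$,
\begin{equation}\label{optU}
D\ \le\ \sum_jp_j\Big(q_jD_j+(1-q_j)\frac Q2\Big)+\frac14|H|^2,\qquad H=\sum_jp_j(1-q_j)\big(\xi\xi\trans-\xi\zeta_j\trans-\zeta_j\xi\trans\big).
\end{equation}
In particular, $\Delta\le\sum_jp_j\Delta_j$.
\end{itemize}
\end{Lemma}
\textbf{Proof.}
By maximality and \eqref{Psi}, for every $(t',x',\mu)$, with $H=S(x',\mu)-S$,
\begin{align}\label{basic}
U(t',x')-U(t,x)\ \le\ &\int\Big(W+\frac{(s-t')^2}{2\eps^2}\Big)d\mu-\int\Big(W+\frac{(s-t)^2}{2\eps^2}\Big)d\mu_\eps\notag\\
&+\frac12\mathrm{tr}(MH)+\frac14|H|^2.
\end{align}
(i) Take $(t',x')=(t,x)$ and $\mu=\mu_\eps+c(\delta_{(s,y)}-\delta_{(s_j,y_j)})$, with $0<c\le p_j$. Dividing by $c$ and letting $c\to0^+$, we find that $(s_j,y_j)$ is a global minimum point of
\[
(s,y)\ \longmapsto\ W(s,y)+\frac{(s-t)^2}{2\eps^2}+\frac12M\zeta(x,y)\cdot\zeta(x,y).
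\]
This gives the polynomial. Comparing with the value at $(t,x)$, we get $(s_j-t)^2/\eps^2+M\zeta_j\cdot\zeta_j\le8K$. Since $|M\zeta_j|^2\le M\zeta_j\cdot\zeta_j$ by \eqref{SM}, the first two bounds in \eqref{optW} follow. Comparing with the value at $(s_j,y_j+z)$, we get the third one.

\noindent(ii) For $\mu=\mu_\eps$, the right-hand side of \eqref{basic} is a polynomial in $(t',x')$. It vanishes at $(t,x)$, and its derivatives there are $\tau$ and $P$.

\noindent(iii) Take $(t',x')=(t,x+z)$ and $\mu=\sum_jp_j\big(q_j\delta_{(s_j,y_j+z)}+(1-q_j)\delta_{(s_j,y_j)}\big)$. The mass which follows the jump keeps the offset $\zeta_j$, while the rest has offset $\zeta_j-\xi$. So $H$ is the matrix in \eqref{optU}, and \eqref{basic} reads
\[
\Delta\ \le\ \sum_jp_j\Big(q_j\Delta_j+(1-q_j)\Big(\frac Q2-M\zeta_j\cdot\xi\Big)\Big)+\frac14|H|^2.
\]
Adding $-z\cdot P=\sum_jp_jM\zeta_j\cdot\xi$ to both sides gives \eqref{optU}. The last claim is the case $q_j=1$.
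\ep

\subsection{Estimate of the jump terms}

In the next proposition, $r^2$ and $r_j^2$ stand for the intensities of the jump $z$ at $x$ and at $y_j$. The point is that the right-hand side is quadratic in the differences $r-r_j$, however large $r$ may be.

\begin{Proposition}\label{P:jump}
Let $0<\eta\le1/(2K)$, $z\in E$, and $r,r_j\ge0$. Set $h=\big(\sum_jp_j(r-r_j)^2\big)^{1/2}$. Then
\begin{equation}\label{jump}
r^2\big(\Delta-z\cdot P\,1_{\{|z|\le\eps\}}\big)-\sum_jp_jr_j^2\Big(\Delta_j-z\cdot P_j1_{\{|z|\le\eps\}}+\frac\eta5\Delta_j^2\Big)\ \le\ \frac C\eta\Big(1\wedge\frac{|z|^2}{\eps^2}\Big)h^2,
\end{equation}
where $C$ depends only on $d$ and $K$.
\end{Proposition}
\textbf{Proof.}
Notice that $|\Delta_j|\le4K$. If $|z|>\eps$, we use $\Delta\le\sum_jp_j\Delta_j$ and \eqref{young} with $r_j$ and $\theta=r-r_j$. They bound the left-hand side of \eqref{jump} by
\[
\sum_jp_j\Big((r^2-r_j^2)\Delta_j-\frac\eta5r_j^2\Delta_j^2\Big)\ \le\ \frac7\eta h^2.
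\]
In the rest of the proof $|z|\le\eps$, so that $|\xi|\le1/2$.

\noindent\emph{Step 1. Change of intensity.} Define
\[
\theta_j\ =\ -h\,\zeta_j\cdot\xi,\qquad\tilde r_j\ =\ r_j+\theta_j,\qquad\tilde h\ =\ \Big(\sum_jp_j(r-\tilde r_j)^2\Big)^{1/2}.
\]
The new intensity $\tilde r_j^2$ favours the jumps which bring $y_j$ closer to $x$. By \eqref{SM} and the triangle inequality,
\begin{equation}\label{theta}
\sum_jp_j\theta_j^2\ =\ h^2S\xi\cdot\xi\ \le\ 2h^2|\xi|^2\ \le\ h^2,\qquad\tilde h\ \le\ 2h.
\end{equation}

\noindent\emph{Step 2. Coupling of the intensities $r^2$ and $\tilde r_j^2$.} Let $q_j=1\wedge(\tilde r_j^2/r^2)$ if $r>0$, and $q_j=1$ if $r=0$. Multiply \eqref{optU} by $r^2$, and add to its right-hand side the terms $p_j(\tilde r_j^2-r^2)^+(D_j+Q/2)$, which are nonnegative by \eqref{optW}. We obtain
\[
r^2D\ \le\ \sum_jp_j\tilde r_j^2D_j+\frac Q2\sum_jp_j|r^2-\tilde r_j^2|+\frac{r^2}4|H|^2.
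\]
Since $|r^2-\tilde r_j^2|\le2r|r-\tilde r_j|+(r-\tilde r_j)^2$ and $0\le Q\le|\xi|^2$, the middle term satisfies
\[
\frac Q2\sum_jp_j|r^2-\tilde r_j^2|\ \le\ \frac Q2\big(2r\tilde h+\tilde h^2\big)\ \le\ 2rhQ+2h^2|\xi|^2.
\]
Next, $r(1-q_j)\le2|r-\tilde r_j|$. Indeed, if $q_j<1$, then $|\tilde r_j|<r$ and $r(1-q_j)=(r-\tilde r_j)(r+\tilde r_j)/r$. Using the Cauchy-Schwarz inequality and $\sum_jp_j|\zeta_j|^2\le2d$, we deduce
\[
r|H|\ \le\ 2|\xi|\sum_jp_j|r-\tilde r_j|\big(|\xi|+2|\zeta_j|\big)\ \le\ C|\xi|\tilde h\ \le\ C|\xi|h.
\]
Altogether,
\begin{equation}\label{coupled}
r^2D\ \le\ \sum_jp_j\tilde r_j^2D_j+2rhQ+Ch^2|\xi|^2.
\end{equation}

\noindent\emph{Step 3. Cancellation of the term $2rhQ$.} Write
\[
\tilde r_j^2D_j\ =\ r_j^2D_j+(\tilde r_j^2-r_j^2)\Delta_j+(\tilde r_j^2-r_j^2)M\zeta_j\cdot\xi.
\]
By \eqref{young} and \eqref{theta},
\begin{equation}\label{price}
\sum_jp_j(\tilde r_j^2-r_j^2)\Delta_j\ \le\ \frac\eta5\sum_jp_jr_j^2\Delta_j^2+\frac{14}\eta h^2|\xi|^2.
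\end{equation}
For the last term we use $\tilde r_j^2-r_j^2=2r\theta_j+2(r_j-r)\theta_j+\theta_j^2$. By \eqref{SM},
\begin{equation}\label{gain}
\sum_jp_j\,2r\theta_j\,M\zeta_j\cdot\xi\ =\ -2rh\sum_jp_j(\zeta_j\cdot\xi)(\zeta_j\cdot M\xi)\ =\ -2rh\,SM\xi\cdot\xi\ \le\ -2rhQ.
\end{equation}
By \eqref{optW}, \eqref{theta}, and the Cauchy-Schwarz inequality,
\begin{equation}\label{rest}
\sum_jp_j\big(2(r_j-r)\theta_j+\theta_j^2\big)M\zeta_j\cdot\xi\ \le\ \sqrt{8K}\,|\xi|\big(2\sqrt2\,h^2|\xi|+2h^2|\xi|^2\big)\ \le\ Ch^2|\xi|^2.
\end{equation}
When \eqref{price}, \eqref{gain}, and \eqref{rest} are inserted in \eqref{coupled}, the terms $\pm2rhQ$ cancel, and we are left with
\[
r^2D\ \le\ \sum_jp_jr_j^2\Big(D_j+\frac\eta5\Delta_j^2\Big)+\frac C\eta h^2|\xi|^2.
\]
This is \eqref{jump} for $|z|\le\eps$.
\ep

\section{Comparison theorem}

Our main result is the following.

\begin{Theorem}\label{T:main}
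Assume \HC, \HL, and \HB. Let $u$ be a bounded usc viscosity subsolution and $w$ a bounded lsc viscosity supersolution of \eqref{HJB}. If $u(T,\cdot)\le w(T,\cdot)$ on $\R^d$, then $u\le w$ on $[0,T]\times\R^d$.
\end{Theorem}

In view of Proposition \ref{P:model}, this contains statement (a) of the Introduction.

\subsection{Proof of the comparison theorem}

Suppose that $(u-w)(t_0,x_0)=3\delta>0$ at some point.

\noindent\emph{Step 1. Choice of the parameters.} Let $K\ge1$ be a bound for $|u|$ and $|w|$, and let $\kappa=\delta/T$. Choose $\eta\in(0,1/(2K)]$ and, by \eqref{chi}, $R\ge1\vee|x_0|$ such that
\[
\frac{\eta K^2}2\ \le\ \delta,\qquad\eta K\|f\|\ \le\ \frac\kappa3,\qquad3K\sup_{x,a}|\Lc^a\chi_R(x)|\ \le\ \frac\kappa3.
\]
Set
\[
U(t,x)\ =\ u(t,x)-\kappa(T-t)-3K\chi_R(x),\qquad W\ =\ w-\frac\eta2w^2.
\]
Then \eqref{UW} holds, $\sup(U-W)\ge2\delta$, and $U-W\le\delta$ at time $T$. In particular, no maximum point of $U-W$ lies at time $T$. We apply Section 3 to $U$ and $W$, with the same notations. By Lemma \ref{L:max} and \eqref{optW}, for all small $\eps$ we have $t<T$ and $s_j<T$ for every $j$. Moreover, $|M|\to0$ as $\eps\to0^+$.

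\noindent\emph{Step 2. The viscosity inequalities.} Let $\varphi$ be the polynomial of Lemma \ref{L:opt}(ii). Then $\varphi+\kappa(T-\cdot)+3K\chi_R$ touches $u$ from above at $(t,x)$. By Lemma \ref{L:point}(i), there is $a\in A$ such that
\[
\tau+\Ic^a[U,P](t,x)+f(x,a)\ \ge\ \kappa-3K\Lc^a\chi_R(x)\ \ge\ \frac{2\kappa}3.
\]
By Lemmas \ref{L:opt}(i) and \ref{L:concave}, for the \emph{same} $a$ and for every $j$,
\[
\tau_j+\Ic^a[W,P_j](s_j,y_j)+\frac\eta5\int_E\Delta_j^2\,\lambda(y_j,a,dz)+f(y_j,a)\ \le\ \frac\kappa3.
\]
We average the latter inequalities with the weights $p_j$ and subtract the result from the former. The time derivatives cancel. By \eqref{Ieps},
\begin{equation}\label{final}
\frac\kappa3\ \le\ J_1+J_2+J_3,
\end{equation}
where
\begin{align*}
J_1\ &=\ \sum_jp_j\big(f(x,a)-f(y_j,a)\big),\qquad\qquad J_2\ =\ \sum_jp_j\big(b_\eps(x,a)-b_\eps(y_j,a)\big)\cdot P_j,\\
J_3\ &=\ \int_E\big(\Delta-z\cdot P1_{\{|z|\le\eps\}}\big)\lambda(x,a,dz)-\sum_jp_j\int_E\Big(\Delta_j-z\cdot P_j1_{\{|z|\le\eps\}}+\frac\eta5\Delta_j^2\Big)\lambda(y_j,a,dz).
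\end{align*}
All these integrals converge absolutely.

\noindent\emph{Step 3. The limit $\eps\to0^+$.} Recall that $|y_j-x|=2\eps|\zeta_j|$ and $\sum_jp_j|\zeta_j|^2\le2d$. Since $f$ is bounded and uniformly continuous in $x$, uniformly in $a$, we have $J_1\to0$. By \eqref{chain},
\[
J_2\ \le\ L\sum_jp_j\big(\eps+2\eps|\zeta_j|\big)\frac{|M||\zeta_j|}{2\eps}\ \le\ C|M|\ \longrightarrow\ 0.
\]
To estimate $J_3$, let $r(z)^2$ and $r_j(z)^2$ be the densities of $\lambda(x,a,\cdot)$ and $\lambda(y_j,a,\cdot)$ with respect to the $\sigma$-finite measure $m=\lambda(x,a,\cdot)+\sum_j\lambda(y_j,a,\cdot)$. Integrating \eqref{jump} with respect to $m(dz)$ and using \eqref{chain}, we get
\[
J_3\ \le\ \frac C\eta\sum_jp_j\Hc_\eps(x,y_j,a)\ \le\ \frac C\eta\,\omega(\eps)\sum_jp_j\big(1+2|\zeta_j|\big)^2\ \le\ \frac C\eta\,\omega(\eps).
\]
As $\eta$ is fixed, the right-hand side tends to zero by \HL. This contradicts \eqref{final}.
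\ep

\subsection{The Cauchy problem and the martingale problem}

Once comparison is available, well-posedness follows by established arguments, namely the relaxed limits of \cite{bs91} and the viscosity approach to martingale problems of \cite{ck15}.

\begin{Corollary}
Assume \HC, \HL, and \HB. For every bounded and uniformly continuous $g\colon\R^d\to\R$, equation \eqref{HJB} has a unique bounded continuous viscosity solution $v$ with $v(T,\cdot)=g$.
\end{Corollary}
\textbf{Proof.}
Only existence remains to be shown. For $\delta\in(0,1]$, let
\[
\Lc^a_\delta\varphi(x)\ =\ \frac{\varphi(x+\delta^3b_\delta(x,a))-\varphi(x)}{\delta^3}+\int_{\{|z|>\delta\}}\big(\varphi(x+z)-\varphi(x)\big)\lambda(x,a,dz),
\]
and $F_\delta(\varphi)=\sup_a[\Lc^a_\delta\varphi+f(\cdot,a)]$. Since $|b_\delta|\le C/\delta$, Taylor's formula and \HC(ii) show that $\Lc_\delta^a\varphi\to\Lc^a\varphi$ uniformly in $(x,a)$, for $\varphi\in C_b^2$. By \eqref{TV}, $F_\delta$ is a Lipschitz map of the space of bounded uniformly continuous functions into itself. Moreover, $\varphi\mapsto F_\delta(\varphi)+c\varphi$ is order preserving for $c$ large. So the ordinary differential equation $\partial_tv_\delta+F_\delta(v_\delta)=0$, $v_\delta(T)=g$, has a unique solution in this space and satisfies the comparison principle.

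For $\phi\in C_b^2(\R^d)$, we can compare $v_\delta$ with $\phi\pm(\|g-\phi\|+C_\phi(T-t))$, where $C_\phi$ does not depend on $\delta$. Hence the $v_\delta$ are uniformly bounded, and their upper and lower relaxed limits $\overline v$ and $\underline v$, as $\delta\to0^+$, are equal to $g$ at time $T$.

Let $\overline v-\varphi$ have a global maximum at $(t,x)$, $t<T$. Set $\tilde\varphi=\varphi+\kappa\beta+c\chi_R$. Here $\kappa>0$, $R>1\vee|x|$, the function $\beta\in C_b^2$ is nonnegative and vanishes only at $(t,x)$, and the constant $c$ exceeds $1+2\|\varphi\|+2\sup_\delta\|v_\delta\|$. Along a subsequence, $v_\delta-\tilde\varphi$ has global maximum points converging to $(t,x)$. At these points $\partial_t\tilde\varphi+F_\delta(\tilde\varphi)\ge0$. We let $\delta\to0^+$, using Lemma \ref{L:cont}, and then $\kappa\to0^+$ and $R\to\infty$, using \eqref{chi}. This shows that $\overline v$ is a subsolution. In the same way $\underline v$ is a supersolution. By Theorem \ref{T:main}, $\overline v=\underline v$, and this function is the required solution.
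\ep

\begin{Corollary}
Let $A$ be a single point, write $\Lc$ for the operator \eqref{L}, and assume \HC, \HL, and \HB. For every $x\in\R^d$, there is exactly one probability measure on the space of c\`adl\`ag paths under which $X_0=x$ and $\varphi(X_s)-\int_0^s\Lc\varphi(X_r)dr$ is a martingale for all $\varphi\in C_b^2(\R^d)$.
\end{Corollary}
\textbf{Proof.}
By Lemma \ref{L:cont} the characteristics are bounded and continuous, and in this case existence is classical, see \cite{str75}. Applying the martingale property to $|\cdot-x|^2/(1+|\cdot-x|^2)$, we see that every solution satisfies
\begin{equation}\label{small}
\E\big[1\wedge|X_s-x|^2\big]\ \le\ Cs.
\end{equation}
Fix $T>0$ and a bounded Lipschitz function $g$. Let $u$ be the usc envelope of the function $(t,x)\mapsto\sup\E[g(X_{T-t})]$, where the supremum runs over all solutions starting from $x$. Let $w$ be the lsc envelope of the corresponding infimum. By \eqref{small}, $u(T,\cdot)=w(T,\cdot)=g$.

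Let $\varphi\in C_b^2$ satisfy $\varphi\ge u$, with equality at $(t,x)$, $t<T$. Choose $(t_n,x_n)\to(t,x)$ and solutions $\P_n$ starting from $x_n$, such that $\E_n[g(X_{T-t_n})]\to\varphi(t,x)$. Given the past up to a time $h<T-t$, the conditional law of $X_{h+\cdot}$ is almost surely a solution starting from $X_h$. Therefore, for large $n$,
\[
\E_n\big[g(X_{T-t_n})\big]\ \le\ \E_n\big[\varphi(t_n+h,X_h)\big]\ =\ \varphi(t_n,x_n)+\E_n\bigg[\int_0^h(\partial_t\varphi+\Lc\varphi)(t_n+s,X_s)ds\bigg].
\]
Let $n\to\infty$, divide by $h$, and let $h\to0^+$. By \eqref{small} and Lemma \ref{L:cont}, $(\partial_t\varphi+\Lc\varphi)(t,x)\ge0$. Thus $u$ is a subsolution of \eqref{HJB} with $f=0$, and similarly $w$ is a supersolution. Theorem \ref{T:main} gives $u\le w$. Hence all solutions starting from $x$ have the same one-dimensional marginals, and these depend continuously on $x$. By successive conditioning, they have the same finite-dimensional distributions.
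\ep

\section{Sharpness of the assumptions}

In this section $A$ is a single point and $f=0$, so that \eqref{HJB} reduces to $\partial_tv+\Lc v=0$. We say that \emph{comparison fails} if there are a subsolution $u$ and a supersolution $w$ with $u(T,\cdot)\le w(T,\cdot)$ and $u(0,0)>w(0,0)$.

\subsection{The H\"older exponent}

\begin{Proposition}
Let $d\ge2$, $0<\alpha<\sigma<2$, $b=0$, and $\lambda(x,dz)=k(x)|z|^{-d-\sigma}1_{\{|z|\le1\}}dz$, where $k\in C^\alpha$ is nonnegative and $k(x)=|x|^\alpha$ for $|x|\le1$. Then \HC{} and \HB{} hold, and comparison fails.
\end{Proposition}
\textbf{Proof.}
The two assumptions are clearly satisfied. Let $\gamma=\sigma-\alpha$. Take a bounded function $\psi$ which equals $|x|^\gamma$ for $|x|\le2$, and which is at least $1$ and smooth with bounded derivatives on $\{|x|\ge1\}$. For $0<|x|\le1$ and $e=x/|x|$, scaling gives
\[
\Lc\psi(x)\ =\ \int_{\{|z|\le1/|x|\}}\big(|e+z|^\gamma-1-\gamma e\cdot z\big)|z|^{-d-\sigma}dz.
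\]
Since $d\ge2$, the function $|\cdot|^\gamma$ is strictly subharmonic, so the bracket has positive mean on every sphere centered at the origin. Thus $\Lc\psi\ge c>0$ on $\{0<|x|\le1\}$. As $\Lc\psi$ is bounded on $\{|x|\ge1\}$, there is $C>0$ such that $\Lc\psi\ge c-C\psi$ on $\R^d\backslash\{0\}$. Define
\[
w(t,x)\ =\ -e^{-C(T-t)}\psi(x)-\frac cC\big(1-e^{-C(T-t)}\big),\qquad u(t,x)\ =\ -\|\psi\|\,1_{\{x\ne0\}}.
\]
Then $\partial_tw+\Lc w\le0$ for $x\ne0$. Since $\gamma<2$, no $C^2$ function touches $w$ from below at a point $(t,0)$. So $w$ is a supersolution.

Now let $\varphi\ge u$ be a test function, with equality at $(t,x)$, $t<T$. If $x\ne0$, then $\varphi$ has a global minimum at $(t,x)$. If $x=0$, then $\Lc\varphi(t,0)=0$ and $\varphi(\cdot,0)$ has a minimum at $t$. In both cases $\partial_t\varphi+\Lc\varphi\ge0$, so $u$ is a subsolution. Finally, $u(T,\cdot)\le-\psi=w(T,\cdot)$ and $w(0,0)<0=u(0,0)$.
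\ep

\subsection{The condition on the compensator}

A function which is periodic in the direction of a jump, with the jump size as a period, feels only the compensator of that jump. If the intensity depends on a transverse coordinate, the compensator is a shear flow. We use a sequence of such shears to send the frequency of a plane wave to infinity in finite time. The construction is in the spirit of Depauw's example for transport equations \cite{dep03}, and the use of jumps which preserve a lattice is reminiscent of \cite{kk20}.

\begin{Proposition}
Let $d=3$ and $\sigma\in(1,2)$. There exist a constant drift $b$, a measure $\nu$ of order $\sigma$ in the sense of \eqref{model}, and a bounded density $k\ge0$ with the following properties. All derivatives of $k$ and $\sqrt k$ with respect to $x$ are bounded, uniformly in $z$; conditions \HC{} and \HL{} hold for $\lambda(x,dz)=k(x,z)\nu(dz)$; and comparison fails for every $T>0$.
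\end{Proposition}
\textbf{Proof.}
We write $x=(x_0,x_1,x_2)$ and denote by $e_0,e_1,e_2$ the canonical basis.

\noindent\emph{Step 1. The operator.} For $n\ge6$, let $i(n)\in\{1,2\}$ have the parity of $n$, and set
\[
z_n=2^{-n}e_{i(n)},\qquad\Lambda_n=3\cdot2^{n-1},\qquad I_n=\Big(\frac1{n+1},\frac1n\Big).
\]
By rescaling a fixed bump function, we obtain nonnegative $\beta_n\in C_c^\infty(I_n)$ with $\int\beta_n^2=1$, such that the supremum norm of each derivative of $\beta_n$ grows at most polynomially in $n$. Let $\ell\colon\R\to[1/2,6]$ be smooth with bounded derivatives, and $\ell(s)=3-s$ for $|s|\le2$. Define
\[
b=e_0,\qquad\nu=\sum_{n\ge6}2^{\sigma n}\delta_{z_n},\qquad k(x,z_n)=2^{-\sigma n}\Lambda_n\,\beta_n(x_0)^2\,\ell(x_{i(n+1)}),
\]
and $k(x,z)=0$ for all other $z$. Since $\sigma>1$, the factor $2^{-\sigma n}\Lambda_n$ decays exponentially, so $k$ and $\sqrt k$ have the stated regularity. Condition \HC{} is clear, and \HL{} follows from Proposition \ref{P:model} with $\alpha=2$. The operator is
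\[
\Lc\varphi(x)\ =\ \partial_0\varphi(x)+\sum_{n\ge6}\Lambda_n\beta_n(x_0)^2\ell(x_{i(n+1)})\big(\varphi(x+z_n)-\varphi(x)-z_n\cdot D\varphi(x)\big).
\]
At each point at most one term of the sum is nonzero, and the jumps do not change $x_0$.

\noindent\emph{Step 2. An oscillating solution.} Define smooth functions $N_1,N_2$ on $(0,\infty)$ as follows. On $[1/6,\infty)$, let $N_{i(6)}=2^6$ and $N_{i(7)}=2^5$. On $\bar I_n$, let
\[
N_{i(n)}(s)\ =\ 2^n,\qquad N_{i(n+1)}(s)\ =\ 2^{n-1}+\Lambda_n\int_s^{1/n}\beta_n^2.
\]
These definitions agree at the endpoints, because $2^{n-1}+\Lambda_n=2^{n+1}$. For $x_0>0$, set
\[
\Theta(x)\ =\ 2\pi\big(N_1(x_0)(x_1-3)+N_2(x_0)(x_2-3)\big).
\]
If $x_0\in I_n$, then $\Theta(x+z_n)=\Theta(x)+2\pi$, $z_n\cdot D\Theta=2\pi$, and $\partial_0\Theta=2\pi\Lambda_n\beta_n^2(3-x_{i(n+1)})$. If $x_0>0$ belongs to no $I_n$, there are no jumps and $\partial_0\Theta=0$. Consequently,
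\begin{equation}\label{cos}
\Lc(\cos\Theta)\ =\ 0\qquad\text{on }\{x_0>0,\ |x_1|\le2,\ |x_2|\le2\}.
\end{equation}
To localize, let
\[
\rho(x)\ =\ x_1^2+x_2^2+9\sum_{n\ge6}2^{-n}\int_{x_0}^\infty\beta_n^2.
\]
This function is smooth, nonnegative, and nonincreasing in $x_0$, and $\rho(0)=9/32$. Since $\ell\le6$ and $6\Lambda_n|z_n|^2=9\cdot2^{-n}$, we have $\Lc\rho\le0$.

\noindent\emph{Step 3. Two subsolutions.} Let $F_\pm=\pm\cos\Theta$ for $x_0>0$, and $F_\pm=1$ for $x_0\le0$. Let $\vartheta\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,T/2]$ and to $0$ on $[T,\infty)$. Define the usc functions
\[
G_\pm(t,x)\ =\ F_\pm(x)-\rho(x)-\vartheta(x_0+T-t),\qquad u_\pm\ =\ \max\{G_\pm,-2\}.
\]
We claim that $u_\pm$ are subsolutions. Let $\varphi\ge u_\pm$ be a test function, with equality at $(t,x)$, $t<T$. If $u_\pm(t,x)=-2$, then $\varphi$ has a global minimum at $(t,x)$, so that $\partial_t\varphi+\Lc\varphi\ge0$ there. Otherwise, $|x_1|,|x_2|<2$, and $\varphi-G_\pm$ has a global minimum at $(t,x)$. If $x_0\ne0$, then $G_\pm$ is smooth near the hyperplane on which the jumps take place. Notice that $\partial_t+\Lc$ annihilates $\vartheta(x_0+T-t)$. By \eqref{cos} and $\Lc\rho\le0$, we get
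\[
(\partial_t+\Lc)\varphi(t,x)\ \ge\ (\partial_t+\Lc)G_\pm(t,x)\ \ge\ 0.
\]
If $x_0=0$, then $\Lc\varphi(t,x)=\partial_0\varphi(t,x)$. For small $s>0$, one of $N_1(s),N_2(s)$ is at least $2^{1/s-1}$. So there is a point $x(s)=(s,x_1(s),x_2(s))$ with $F_\pm(x(s))=1$ and $|x_i(s)-x_i|\le2^{1-1/s}$ for $i=1,2$. Hence
\[
\varphi(t+s,x(s))\ \ge\ 1-\rho(x(s))-\vartheta(T-t)\ \ge\ \varphi(t,x)+o(s),
\]
which gives $(\partial_t+\partial_0)\varphi(t,x)\ge0$. The claim is proved.

\noindent\emph{Step 4. Conclusion.} Let $g=(1-\vartheta(x_0))\cos\Theta$ for $x_0>0$, and $g=0$ for $x_0\le0$. Then $u_\pm(T,x)\le F_\pm(x)-\vartheta(x_0)\le\pm g(x)$. Since the equation is linear, $w=-u_-$ is a supersolution, and $u_+(T,\cdot)\le g\le w(T,\cdot)$. However, $u_+(0,0)=23/32$ and $w(0,0)=-23/32$.
\ep

\appendix

\section{Appendix}

\subsection{Proof of Proposition \ref{P:model}}

It is enough to show that a nonnegative $k\in C^\alpha$ satisfies
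\begin{equation}\label{sqrt}
\big(\sqrt{k(x)}-\sqrt{k(y)}\big)^2\ \le\ C|x-y|^\alpha,
\end{equation}
with $C$ depending only on $\alpha$ and on the $C^\alpha$ norm of $k$. Indeed, \HL{} then follows from \eqref{order}. Moreover, $b_\eps=b$ in case (i), while in case (ii) $b_\eps$ is Lipschitz in $x$, uniformly in $\eps$ and $a$.

Estimate \eqref{sqrt} is a form of Glaeser's inequality. Let $r=|x-y|>0$. The left-hand side of \eqref{sqrt} is at most $|k(x)-k(y)|$, which settles the case $\alpha\le1$. For $\alpha>1$, Taylor's formula and $k\ge0$ give, for all $s>0$,
\[
s|Dk(x)|\ \le\ k(x)+Cs^\alpha,\qquad|k(y)-k(x)|\ \le\ r|Dk(x)|+Cr^\alpha.
\]
If $k(x)\le r^\alpha$, we take $s=r$ and obtain $|k(y)-k(x)|\le Cr^\alpha$. If $k(x)>r^\alpha$, we take $s=k(x)^{1/\alpha}$ and obtain, since $1/2-1/\alpha\le0$,
\[
\big|\sqrt{k(y)}-\sqrt{k(x)}\big|\ \le\ \frac{|k(y)-k(x)|}{\sqrt{k(x)}}\ \le\ C\big(r\,k(x)^{1/2-1/\alpha}+r^\alpha k(x)^{-1/2}\big)\ \le\ Cr^{\alpha/2}.
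\]
\ep

\subsection{Proof of Lemma \ref{L:point}}

(i) We may assume $\varphi(t,x)=u(t,x)$. Replace $\varphi$ by $\beta\varphi+(1-\beta)\|u\|$, where $\beta$ is a smooth cutoff with small support which equals $1$ near $(t,x)$. Then $\varphi\in C_b^2$ and $\varphi\ge u$ everywhere. The function $\psi=\varphi-u$ is nonnegative and lsc. Hence it is the pointwise limit of a nondecreasing sequence of smooth functions $\psi_n\ge0$ with compact support in the relatively open set $\{\psi>0\}$. Each $\varphi-\psi_n$ is a test function which lies above $u$ and coincides with $\varphi$ near $(t,x)$. By the subsolution property and \HC(iii), the sets
\[
A_n\ =\ \Big\{a\in A\colon\partial_t\varphi(t,x)+\Lc^a\varphi(t,x)-\int_E\psi_n(t,x+z)\lambda(x,a,dz)+f(x,a)\ge0\Big\}
\]
are nonempty and compact. They decrease with $n$, so they have a common point $a$. By monotone convergence, $\psi(t,x+\cdot)$ is integrable with respect to $\lambda(x,a,\cdot)$, and the inequality defining $A_n$ holds with $\psi$ in place of $\psi_n$. This is the assertion.

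\noindent(ii) The same construction applies to $\psi=w-\varphi$ and the test functions $\varphi+\psi_n$. The supersolution inequality holds for every $a$ and every $n$, and we conclude by monotone convergence for each fixed $a$.
\ep

\end{document}
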